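\documentclass[11pt, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\one{\mathbf{1}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\eps{\varepsilon}
\newcommand\Elog{\mathbb{E}^{\log}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Anti-concentration along arithmetic progressions]{Anti-concentration along arithmetic progressions\\ and ties in the M\"obius and Liouville races}
\author{Claude}
\date{Autonomous unpublished manuscript}

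\begin{document}

\begin{abstract}
We prove a Littlewood--Offord inequality for arithmetic progressions. If $N$ is a large prime and $A\subseteq\Z/N\Z$ is any set with density bounded away from $0$ and $1$, then a random $k$-term progression contains a prescribed number of elements of $A$ with probability at most $(\log k)^{-1/2+o(1)}$. No bound smaller than a constant times $1/\log k$ is possible. We prove a similar estimate for progressions with prime difference in ergodic systems. From it we deduce, unconditionally, that the Mertens function is equidistributed in logarithmic density to every modulus, and that the zeros of the Mertens function and of P\'olya's function have logarithmic density zero. This answers Pomerance's question on the density of ties in the case of the M\"obius and Liouville races.
\end{abstract}

\maketitle

\section{Introduction and Background}

\subsection{Distribution of a set on progressions}

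Roth's discrepancy theorem says that no set of integers of intermediate density is evenly distributed on all arithmetic progressions \cite{Roth}. Its proof is a mean square estimate, which is especially simple in a cyclic group. Let $N>k$ be prime, let $A\subseteq\Z/N\Z$ have density $\alpha$, choose $x,d\in\Z/N\Z$ uniformly and independently, and put
\[
S_{A,k}:=\#\{1\le j\le k: x+jd\in A\}.
\]
The points $x+jd$ are pairwise independent, so $S_{A,k}$ has mean $\alpha k$ and variance $k\alpha(1-\alpha)$.

The variance says little about a typical progression, because it can come from a small proportion of them. Indeed, sums of pairwise independent variables can remain bounded in probability as the number of terms grows \cite{Jan, BKR}. One may therefore ask whether $A$ can be chosen so that a fixed positive proportion of all long progressions meet it in exactly the same number of points. For sums of independent signs, such concentration is ruled out by the Erd\H{o}s--Littlewood--Offord inequality \cite{Erd}. The corresponding question for the edges spanned by $k$ random vertices of a large graph is the edge-statistics problem \cite{AHKT, KST}. For progressions we know of no earlier bound that tends to zero. Our first theorem gives one as soon as the variance is large.

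\begin{theorem}\label{AP-theorem}
There is an absolute constant $C$ with the following property. Let $k\in\N$, let $N\ge N_0(k)$ be prime, and let $A\subseteq\Z/N\Z$ have density $\alpha$, where $R:=k\alpha(1-\alpha)\ge16$. Then
\[
\max_{s\in\Z}\Pr(S_{A,k}=s)\le C\,\frac{(\log\log R)^{3/2}}{(\log R)^{1/2}}.
\]
The same bound holds for $|\Pr(S_{A,k}\equiv s \bmod m)-1/m|$, for all $m\in\N$ and $s\in\Z$.
\end{theorem}

For fixed $\alpha\in(0,1)$, it follows that $|S_{A,k}-\alpha k|\ge(\log k)^{1/2-o(1)}$ on almost every progression. Logarithmic decay is the true behavior: when $A$ is an interval of density $1/2$, some value has probability $\gg1/\log k$ (Section \ref{examples}). The best exponent of the logarithm thus lies between $1/2$ and $1$. We do not determine it, and the proof gives no bound for $N_0(k)$.

\subsection{Ties in races}

Pomerance asked for an unconditional proof that the ties $\pi(x;q,a)=\pi(x;q,b)$ in a prime number race have natural or logarithmic density zero \cite[Problem 13]{HKMN}. In logarithmic density this is known under the Generalized Riemann Hypothesis together with some linear independence of the ordinates of the zeros \cite{RS, MN, Dev}.

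The same question arises for two other classical races, between the integers with an even and an odd number of prime factors, with or without restriction to squarefree integers. The leads in these races are the functions of Mertens and P\'olya,
\[
M(n)=\sum_{j\le n}\mu(j),\qquad L(n)=\sum_{j\le n}\lambda(j).
\]
Their limiting distributions were determined by Ng \cite{Ng} and Humphries \cite{Hum}, assuming the Riemann Hypothesis, linear independence, and a bound for the negative second moment of $\zeta'$ at the zeros. Under those hypotheses the ties have logarithmic density zero. We prove this with no hypothesis, in a stronger form.

\begin{theorem}\label{Mertens-theorem}
For all $m\in\N$ and $s\in\Z$, the sets
\[
\{n: M(n)\equiv s \bmod m\}\qquad\text{and}\qquad\{n: \tfrac12(n-L(n))\equiv s \bmod m\}
\]
have logarithmic density $1/m$. For every $c\ge0$, the sets $\{n:|M(n)|\le c\}$ and $\{n:|L(n)|\le c\}$ have logarithmic density zero.
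\end{theorem}

Here $\frac12(n-L(n))$ counts the $j\le n$ with $\lambda(j)=-1$, so the case $m=2$ shows that $\lambda(n!)$ takes each sign with logarithmic density $1/2$. We do not obtain natural density, and the method does not apply to races between primes.

Theorem \ref{Mertens-theorem} is a statement about arbitrarily long blocks of values of $\mu$ and $\lambda$, and it is predicted by the logarithmic Chowla conjecture. That conjecture was proved for two shifts by Tao \cite{Tao} (see \cite{OAI} for ordinary averages) and for an odd number of shifts by Tao and Ter\"av\"ainen \cite{TT}; for its status in even order, see \cite{Lic}. For an even number $k\ge4$ of consecutive shifts, the best bound we have found in the literature is $1/2$. It comes from an argument of Matom\"aki and Sawin; see \cite[Proposition 7.1]{TT} and \cite[\S4]{Saw}. We deduce Theorem \ref{Mertens-theorem} from a bound that decays with $k$.

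\begin{theorem}\label{block-theorem}
Let $f$ be $\lambda$ or $\mu$, let $k\ge64$, and let $\theta\in\R$ with $2\theta\notin\Z$. Then
\[
\limsup_{x\to\infty}\Big|\Elog_{n\le x}\,e\Big(\theta\sum_{j=1}^kf(n+j)\Big)\Big|\ll\frac1{\|2\theta\|}\Big(\frac{\log\log k}{\log k}\Big)^{1/2}.
\]
In particular, taking $f=\lambda$ and $\theta=1/4$,
\[
\limsup_{x\to\infty}\big|\Elog_{n\le x}\,\lambda(n+1)\cdots\lambda(n+k)\big|\ll\Big(\frac{\log\log k}{\log k}\Big)^{1/2}.
\]
\end{theorem}

\subsection{Overview}

All three theorems come down to bounding the mean of a product $\Pi=\xi_1\cdots\xi_k$, where $(\xi_j)$ is a stationary sequence with finitely many values on the unit circle. The structure theory recalled in Section \ref{background} lets us read the $\xi_j$ off a random progression in a nilmanifold. This reduction follows Frantzikinakis \cite{Fra} and Frantzikinakis and Host \cite{FH}.

We then need no explicit formula for the law of the progression. As in the Kronecker--Weyl theorem, it is built from the Haar measure of an orbit closure, and so it is invariant under a connected group. This gives a flow which preserves the law and which alters each $\xi_j$ with a probability varying continuously from $0$. After conditioning on residue classes, these events are pairwise independent. If the expected number of alterations in a set of indices is small but not negligible, there is therefore a fair chance of exactly one, and exactly one alteration must change the product. Pairwise independence is used in the same way to isolate a single error in the analysis of Reed--Muller tests \cite{BKSSZ}.

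Used once, this observation only keeps $|\E\Pi|$ away from $1$. In Section \ref{flow-section} we use it at about $\log k/\log\log k$ scales. Let $h$ be an average of $\Pi$ along the flow, and let $\sigma$ be the shift. If $\ell$ is small enough in terms of the averaging time, then
\[
\sigma^\ell h\approx\Delta h,\qquad\Delta=\overline{\xi_1\cdots\xi_\ell}\,\xi_{k+1}\cdots\xi_{k+\ell}.
\]
Flowing for a somewhat longer time alters exactly one factor of $\Delta$ with fair probability. Hence $h$ cannot be nearly invariant over that time, and further averaging lowers $\|h\|_2^2$ by an amount of order at least $\|h\|_2^4$. Iterating gives the exponent $1/2$.

Section \ref{nil-section} constructs the flow, Section \ref{main-section} proves the three theorems, and Section \ref{examples} gives examples that limit possible improvements.

\subsection{Notation}

Constants implied by $\ll$ and $\mathrm{O}$ are absolute. We write $\T=\R/\Z$, $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, $\mathbb S$ for the unit circle, and $\PP$ for the set of primes. For $R\ge16$ we put $\Psi(R)=(\log\log R/\log R)^{1/2}$. Logarithmic averages are $\Elog_{n\le x}u_n=(\log x)^{-1}\sum_{n\le x}u_n/n$. For an infinite set $\cD\subseteq\N$, $\E_{d\in\cD}$ is the limit as $D\to\infty$ of the average over $\cD\cap[1,D]$. The shift on a sequence space is $(\sigma v)_j=v_{j+1}$, and transformations act on functions by composition. For $0<\rho\le2$, a function with values in $\mathbb S$ is \emph{$\rho$-separated} if any two of its distinct values are at distance at least $\rho$.

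\section{Background on Multiple Averages, Nilsystems, and Multiplicative Functions}\label{background}

\subsection{Nilsystems}

A nilsystem is a compact quotient $Y=G/\Gamma$ of a nilpotent Lie group by a discrete subgroup, with its Haar measure and the translation by an element $a\in G$. We use the following standard facts \cite[Chapters 10--11]{HK18}. An ergodic nilsystem is minimal. Its connected components can be labeled by a continuous map $c:Y\to\Z/q\Z$ with $c(ay)=c(y)+1$. The identity component $G^0$ acts transitively on each of them, and every positive power of $a^q$ is ergodic on each of them. In particular, an eigenfunction whose eigenvalue is a root of unity is a function of $c$. Every element of a connected nilpotent Lie group lies on a one-parameter subgroup.

The Kronecker--Weyl theorem extends to this setting as follows \cite{Lei}.

\begin{theorem}[Leibman]\label{Leibman}
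Let $a_1,a_2\in G$ commute and let $y\in G/\Gamma$. The closure of the orbit of $y$ under $\langle a_1,a_2\rangle$ equals $Hy$ for a closed subgroup $H\le G$. The action of $\langle a_1,a_2\rangle$ on $Hy$ is minimal, and its only invariant probability measure is the $H$-invariant one.
\end{theorem}

\subsection{Multiple ergodic averages}

A \emph{system} $(X,\nu,T)$ is an invertible measure-preserving transformation of a standard probability space. Its rational Kronecker factor $\cK$ is the $\sigma$-algebra generated by the sets invariant under some positive power of $T$. For bounded functions $f_1,\dots,f_k$, put
\[
I_\cD(f_1,\dots,f_k):=\E_{d\in\cD}\int\prod_{j=1}^kT^{jd}f_j\,d\nu,\qquad I_{\cD,k}(f):=I_\cD(f,\dots,f).
\]

\begin{theorem}[Host--Kra \cite{HK05}; see also \cite{Zie07}]\label{Host-Kra}
If $\cD$ is an infinite arithmetic progression, then $I_\cD$ exists. If the system is ergodic, it has an increasing sequence of factors $Z_1,Z_2,\dots$, each an inverse limit of ergodic nilsystems, such that for all $k$ and all such $\cD$, the value of $I_\cD$ is unchanged when each $f_j$ is replaced by its conditional expectation on $Z_\infty=\bigvee_sZ_s$.
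\end{theorem}

This is usually stated for $\cD=\N$. The case $\cD=W\N+b$ follows by writing $T^{j(Wn+b)}f_j=T^{jWn}(T^{jb}f_j)$ and applying that case with $kW$ functions, all but $k$ of them equal to $1$.

The next theorem rests on the work of Green, Tao and Ziegler on linear equations in primes \cite{GT10, GT12, GTZ}.

\begin{theorem}[Frantzikinakis--Host--Kra \cite{FHK07, FHK13}]\label{FHK}
In every system $I_\PP$ exists, and with $W=\prod_{p<w}p$,
\[
I_\PP(f_1,\dots,f_k)=\lim_{w\to\infty}\frac1{\varphi(W)}\sum_{\substack{1\le b\le W\\(b,W)=1}}I_{W\N+b}(f_1,\dots,f_k).
\]
\end{theorem}

Consequently, given an ergodic system, a bounded function $F$, an integer $k$ and $\eta>0$, there is a factor $Y$ which is an ergodic nilsystem and satisfies
\begin{equation}\label{nil-approx}
\big|I_{\cD,k}(F)-I_{\cD,k}(\E(F\mid Y))\big|\le\eta
\end{equation}
simultaneously for $\cD=\PP$ and for all infinite progressions $\cD$. Indeed, by martingale convergence we can make $\E(F\mid Y)$ as close as we like to $\E(F\mid Z_\infty)$ in $L^1$.

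\subsection{Furstenberg measures}

Let $f$ be $\lambda$ or $\mu$, extended by zero to $\Z$. A \emph{Furstenberg measure} of $f$ is a weak limit, along some sequence $x\to\infty$, of the logarithmic averages over $n\le x$ of the point masses at $(f(n+j))_{j\in\Z}$. It is a shift-invariant probability measure on $\{-1,0,1\}^\Z$, whose coordinates we denote by $x_j$. The following identity is implicit in \cite{Tao} and is stated in \cite[\S3]{FH}.

\begin{theorem}[Tao]\label{Tao-identity}
If $\nu$ is a Furstenberg measure of $\lambda$ or $\mu$, then for all integers $j_1,\dots,j_r$, not necessarily distinct,
\[
\int x_{j_1}\cdots x_{j_r}\,d\nu=(-1)^r\,\E_{p\in\PP}\int x_{pj_1}\cdots x_{pj_r}\,d\nu.
\]
\end{theorem}

We also need cancellation in short intervals \cite[Theorems 1.3 and 1.7]{MRT}, and the statistics of the squarefree numbers \cite{Mir, CS}.

\begin{theorem}[Matom\"aki--Radziwi\l\l--Tao]\label{MRT}
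For $f\in\{\lambda,\mu\}$ and $t\in\R$,
\[
\lim_{D\to\infty}\limsup_{x\to\infty}\frac1x\sum_{n\le x}\Big|\frac1D\sum_{j=1}^Df(n+j)e(tj)\Big|=0.
\]
\end{theorem}

\begin{theorem}[Mirsky]\label{Mirsky}
Under a Furstenberg measure of $\mu$, the sequence $(x_j^2)$ has the law of the indicator of
\[
\{j\in\Z: j\not\equiv z_p\bmod p^2\text{ for every prime }p\},
\]
where the $z_p\in\Z/p^2\Z$ are uniform and independent. This law is ergodic under the shift, and $x_0^2$ has mean $6/\pi^2$.
\end{theorem}

\section{Products Along a Flow}\label{flow-section}

This section contains the main estimate, and uses none of the results above. Let $V$ be a compact metric space with a continuous flow $(g_s)_{s\in\R}$, which acts on $V^\Z$ coordinatewise. A \emph{model} is a Borel probability measure on $V^\Z$, together with a finite Borel partition $\cC$, such that:
\begin{enumerate}
\item[(M1)] the shift preserves the measure and permutes the cells of $\cC$, up to null sets;
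\item[(M2)] the flow preserves the measure and each cell;
\item[(M3)] conditionally on each cell of positive measure, the coordinates $v_j$ are pairwise independent.
\end{enumerate}
Fix a model and a $\rho$-separated Borel function $F:V\to\mathbb S$. Define
\begin{gather*}
\xi_j=F(v_j),\qquad\Omega_j(s)=\{F(g_sv_j)\ne F(v_j)\},\\
\eps_j(s)=\Pr(\Omega_j(s)\mid\cC),\qquad\eps(s)=\Pr(\Omega_0(s)).
\end{gather*}
Composition with the flow is a strongly continuous unitary group $(U_s)$ on $L^2$. Hence $\eps(s)$, and $\eps_j(s)$ on each cell, are continuous in $s$ and vanish at $0$. By (M2), $\eps$ is even and subadditive.

\begin{prop}\label{flow-bound}
Let $k\in\N$, $0<\kappa\le1$ and $\Lambda\ge1$, with $R:=k\kappa\ge16$. Suppose that $\eps(s)\ge\kappa$ for some $s$, and that
\begin{equation}\label{variance-hyp}
\Var\Big(\sum_{j=1}^\ell\eps_j(s)\Big)\le\Lambda\,\ell\,\eps(s)\qquad(1\le\ell\le k,\ s\in\R).
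\end{equation}
Then
\[
|\E\,\xi_1\cdots\xi_k|\ll\frac1\rho\Big(\frac{\log(\Lambda\log R)}{\log R}\Big)^{1/2}.
\]
\end{prop}

We keep these hypotheses for the rest of the section. Put
\[
K=\lceil(\log R)^4\rceil,\qquad B=\Lambda K^3,\qquad n=\Big\lfloor\frac{\log R}{\log B}\Big\rfloor,\qquad\kappa_i=\frac{B^i}k\quad(0\le i\le n).
\]
Since $\kappa_i\le\kappa$, there is a least $\tau_i>0$ with $\eps(\tau_i)=\kappa_i$. Subadditivity gives
\begin{equation}\label{subadditive}
\eps(s)\le\lceil|s|/\tau_i\rceil\,\kappa_i,\qquad\text{and hence}\qquad\tau_{i+1}\ge(B-1)\tau_i.
\end{equation}
Let $\gamma$ be the standard Gaussian measure on $\R$, and set
\[
\Pi=\xi_1\cdots\xi_k,\qquad h_i=\int_\R U_{\tau_iz}\Pi\,d\gamma(z),\qquad\cE_i=\|h_i\|_2^2.
\]
Then $|h_i|\le1$ and $\E h_i=\E\Pi$, so $|\E\Pi|^2\le\cE_i\le1$. In the spectral representation of $(U_s)$, the function $h_i$ is obtained from $\Pi$ by the multiplier $\exp(-\tau_i^2y^2/2)$, $y\in\R$. These multipliers are positive and decrease with $i$. Since $(a-b)^2\le a^2-b^2$ for $a\ge b\ge0$, we have
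\begin{equation}\label{energy}
\|h_i-h_{i+2}\|_2^2\le\cE_i-\cE_{i+2}.
\end{equation}

We will flow for a time that depends on the cell. If $t$ is a real $\cC$-measurable function, write $U_tf(v)=f(g_{t(v)}v)$. By (M2), the map $v\mapsto g_{t(v)}v$ preserves the measure.

\begin{lemma}\label{near-invariance}
Let $0\le i\le n-2$ and $0\le\ell\le k$.
\begin{enumerate}
\item If $t$ is $\cC$-measurable with values in $[0,\tau_{i+1}]$, then
\[
\|U_t\sigma^\ell h_i-\sigma^\ell h_i\|_2\le2(\cE_i-\cE_{i+2})^{1/2}+\frac1{B-1}.
\]
\item The function $\psi_i=\overline\Pi h_i$ satisfies $\|\sigma^\ell\psi_i-\psi_i\|_2\le4(\ell\kappa_i)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two Gaussian densities with variance $\tau^2$ and means differing by $s$ are at $L^1$ distance at most $|s|/\tau$. Since $\sigma^\ell h_{i+2}$ is a Gaussian average of $\sigma^\ell\Pi$ along the flow, \eqref{subadditive} gives the pointwise bound
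\[
|U_t\sigma^\ell h_{i+2}-\sigma^\ell h_{i+2}|\le\tau_{i+1}/\tau_{i+2}\le1/(B-1).
\]
Part (1) follows from \eqref{energy} and the triangle inequality.

For (2), note that $\psi_i=\int\prod_{j=1}^k\big(\overline{\xi_j}\,U_{\tau_iz}\xi_j\big)\,d\gamma(z)$. Applying $\sigma^\ell$ removes $\ell$ factors from this product and inserts $\ell$ others. The factor with index $j$ equals $1$ outside $\Omega_j(\tau_iz)$. Therefore, by Jensen's inequality and \eqref{subadditive},
\[
\|\sigma^\ell\psi_i-\psi_i\|_2^2\le4\cdot2\ell\int\eps(\tau_iz)\,d\gamma(z)\le8\ell\kappa_i\int(1+|z|)\,d\gamma(z)\le16\ell\kappa_i.\qedhere
\]
\end{proof}

We now show that the energy must drop between scales.

\begin{lemma}\label{decrement}
For $0\le i\le n-2$, we have $\rho^2\cE_i^2\ll\cE_i-\cE_{i+2}+K^{-1/2}$.
\end{lemma}

\begin{proof}
Write $h=h_i$, $\beta=\cE_i/2\le1/2$ and $\ell=\lfloor1/(K^2\kappa_i)\rfloor$. Since $1/k\le\kappa_i\le B^{-2}$, we have $\ell\ge1$ and
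\begin{equation}\label{ell-size}
K\ell\le k,\qquad\ell\kappa_i\le K^{-2},\qquad\ell\kappa_{i+1}\ge\Lambda K/2\ge1.
\end{equation}
Let $\mathcal I=\{1,\dots,\ell\}\cup\{k+1,\dots,k+\ell\}$.

\emph{Choice of the time.} Let $\mathcal G$ be the union of the cells on which $\sum_{j\in\mathcal I}\eps_j(\tau_{i+1})\ge\beta$. The part of this sum with $j\le\ell$ has mean $\ell\kappa_{i+1}\ge2\beta$. Chebyshev's inequality, \eqref{variance-hyp} and \eqref{ell-size} give
\[
1-\Pr(\mathcal G)\le\frac{4\Lambda}{\ell\kappa_{i+1}}\le\frac8K.
\]
On each cell in $\mathcal G$, use continuity to choose $t\in[0,\tau_{i+1}]$ with $\sum_{j\in\mathcal I}\eps_j(t)=\beta$. Put $t=0$ on the other cells. Let
\[
J=\sum_{j\in\mathcal I}\one_{\Omega_j(t)}
\]
be the number of $j\in\mathcal I$ for which $U_t\xi_j\ne\xi_j$. By construction and (M3),
\begin{equation}\label{J-moments}
\E(J\mid\cC)=\beta\one_{\mathcal G},\qquad\E\,J(J-1)\le\beta^2,\qquad\|J\|_2\le1.
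\end{equation}

\emph{Single alterations occur where $h$ is large.} By \eqref{ell-size}, the sets $\mathcal I+b\ell$ with $0\le b<K$ are disjoint. By (M1), each $\sigma^{b\ell}t$ is $\cC$-measurable. Thus, conditionally on $\cC$, the function $\sum_{0\le b<K}\sigma^{b\ell}J$ is a sum of pairwise independent indicators with mean at most $K$. The average $J^*=K^{-1}\sum_{0\le b<K}\sigma^{b\ell}J$ therefore has conditional variance at most $1/K$. Its conditional mean is $\beta K^{-1}\sum_b\sigma^{b\ell}\one_{\mathcal G}$, and so
\[
\E|J^*-\beta|\le K^{-1/2}+8/K.
\]
Since $|h|=|\psi_i|\le1$, Lemma \ref{near-invariance}(2) and \eqref{ell-size} give $\big\|\sigma^{b\ell}|h|^2-|h|^2\big\|_2\le8K^{-1/2}$ for $0\le b<K$. By stationarity,
\[
\E\big(|h|^2J\big)=\E\big(\sigma^{b\ell}|h|^2\cdot\sigma^{b\ell}J\big)=\E\big(|h|^2\,\sigma^{b\ell}J\big)+\mathrm O(K^{-1/2}).
\]
Averaging over $b$, we obtain $\E(|h|^2J)=\beta\cE_i+\mathrm O(K^{-1/2})$. Now $\one_{J=1}\ge J-J(J-1)$, so \eqref{J-moments} yields
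\begin{equation}\label{single}
\E\big(|h|^2\one_{J=1}\big)\ge\beta\cE_i-\beta^2-\mathrm O(K^{-1/2})=\tfrac14\cE_i^2-\mathrm O(K^{-1/2}).
\end{equation}

\emph{Comparison of the shift and the flow.} Let
\[
\Delta=\overline\Pi\,\sigma^\ell\Pi=\overline{\xi_1\cdots\xi_\ell}\,\xi_{k+1}\cdots\xi_{k+\ell}.
\]
When $J=1$, the operator $U_t$ changes exactly one factor of $\Delta$, so $|U_t\Delta-\Delta|\ge\rho$. On the other hand, $\sigma^\ell h-\Delta h=\sigma^\ell\Pi\cdot(\sigma^\ell\psi_i-\psi_i)$ has $L^2$ norm at most $4/K$, by Lemma \ref{near-invariance}(2). We have the identity
\[
(U_t\Delta-\Delta)h=(U_t\Delta)(h-U_th)+U_t(\Delta h-\sigma^\ell h)+(U_t\sigma^\ell h-\sigma^\ell h)+(\sigma^\ell h-\Delta h).
\]
Bounding the first and third terms by Lemma \ref{near-invariance}(1), we find
\[
\rho^2\,\E\big(|h|^2\one_{J=1}\big)\le\|(U_t\Delta-\Delta)h\|_2^2\ll\cE_i-\cE_{i+2}+K^{-2}.
\]
Together with \eqref{single} and $\rho\le2$, this proves the lemma.
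\end{proof}

\begin{proof}[Proof of Proposition \ref{flow-bound}]
We have $\log B\ll\log(\Lambda\log R)$, so the claim is trivial if $n<2$. Assume $n\ge2$. Let $\delta=|\E\Pi|$, and let $C_0$ be the constant implied in Lemma \ref{decrement}. If $\rho^2\delta^4<2C_0K^{-1/2}$, then
\[
\delta\ll\rho^{-1/2}K^{-1/8}\ll\rho^{-1}(\log R)^{-1/2},
\]
which suffices. Otherwise, since $\cE_i\ge\delta^2>0$, Lemma \ref{decrement} gives
\[
\frac1{\cE_{i+2}}-\frac1{\cE_i}\ge\frac{\cE_i-\cE_{i+2}}{\cE_i^2}\ge\frac{\rho^2}{2C_0}\qquad(0\le i\le n-2).
\]
Summing over even $i$, we conclude that $\delta^{-2}\ge\lfloor n/2\rfloor\rho^2/(2C_0)\gg\rho^2\log R/\log B$.
\end{proof}

\section{Distribution of Progressions in Nilsystems}\label{nil-section}

Let $Y=G/\Gamma$ be an ergodic nilsystem, with $a$, $q$ and $c$ as in Section \ref{background}. Let $\cD$ be $\PP$ or an infinite progression. Choose $y\in Y$ according to Haar measure and $d$ uniformly from $\cD\cap[1,D]$. By Theorems \ref{Host-Kra} and \ref{FHK}, the law of $(a^{jd}y)_{j\in\Z}$ converges weakly as $D\to\infty$. The limit $\nu_\cD$ is a shift-invariant measure on $Y^\Z$, and its marginals are Haar measure. By approximation in $L^1$,
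\[
\int f_1(y_1)\cdots f_k(y_k)\,d\nu_\cD=I_\cD(f_1,\dots,f_k)
\]
for all bounded Borel functions $f_j$. Partition $Y^\Z$ into the cells
\[
C_{z,u}=\{c(y_0)=z,\ c(y_1)=z+u\},\qquad z,u\in\Z/q\Z.
\]
Conditioning on $C_{z,u}$ amounts to requiring $c(y)=z$ and $d\equiv u\bmod q$. In particular, $c(y_j)=z+ju$ almost surely on this cell, and the shift carries it to $C_{z+u,u}$.

The first part of the next lemma is a familiar consequence of the description of $\nu_\N$ in \cite{Zie05}. We include a direct proof.

\begin{lemma}\label{nil-lemma}
The measure $\nu_\cD$ has the following properties.
\begin{enumerate}
\item It is invariant under the coordinatewise action of $G^0$.
\item Conditionally on a cell $C_{z,u}$ of positive measure, the $y_j$ are pairwise independent, and $y_j$ is uniform on the component $c^{-1}(z+ju)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to treat the law of $(y_1,\dots,y_k)$ for each $k$. By Theorem \ref{FHK} we may assume $\cD=W\N+b$. In $G^k$, put $a_1=(a,\dots,a)$ and $a_2=(a,a^2,\dots,a^k)$. Let $o$ be the base point of $G^k/\Gamma^k$, and write its orbit closure under $\langle a_1,a_2\rangle$ as $Ho$, by Theorem \ref{Leibman}.

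Since $Y$ is minimal, $Ho$ contains the diagonal of $Y^k$. Thus $(g,\dots,g)\in H\Gamma^k$ for every $g\in G^0$, and the closed subgroup $\{g\in G^0:(g,\dots,g)\in H\}$ has countable index in $G^0$. By Baire's theorem it is open, so it is all of $G^0$.

The law of $(y_1,\dots,y_k)$ is supported on $Ho$ and is invariant under $\langle a_1,a_2^W\rangle$. Let $O$ be the orbit closure of $o$ under this smaller group. The sets $a_2^iO$ with $0\le i<W$ cover $Ho$. By Theorem \ref{Leibman} they are minimal and uniquely ergodic for the smaller group. Any two are therefore equal or disjoint, so they are open and closed in $Ho$. Our law is a convex combination of the normalized restrictions to these sets of the $H$-invariant measure. The diagonal copy of $G^0$ is a connected subgroup of $H$, so it preserves each restriction. This proves (1).

For (2), let $i<j$ and let $f,f'$ be continuous on $Y$. Then
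\[
\int_{C_{z,u}}f(y_i)f'(y_j)\,d\nu_\cD=\E_{d\in\cD}\,\one_{d\equiv u\,(q)}\int_{c^{-1}(z+iu)}f(y)f'(a^{(j-i)d}y)\,dy.
\]
For irrational $t$ we have $\E_{d\in\cD}\one_{d\equiv u\,(q)}e(td)=0$; when $\cD=\PP$ this is Vinogradov's theorem. If $f'$ has mean zero on every component, then its spectral measure gives no mass to the rationals, and the right side vanishes by the spectral theorem. In general we may therefore replace $f'$ by its mean on each component, which gives (2).
\end{proof}

When $\cD=\PP$, the labels $z$ and $u$ are independent and uniform on $\Z/q\Z$ and $(\Z/q\Z)^\times$, respectively. We have no control on $q$, so we need \eqref{variance-hyp} uniformly in $q$.

\begin{lemma}\label{variance-lemma}
Let $z$ and $u$ be distributed in this way, and let $f:\Z/q\Z\to[0,1]$ have mean $\bar f$. If $k\ge16$ and $1\le\ell\le k$, then
\[
\Var\Big(\sum_{j=1}^\ell f(z+ju)\Big)\ll\ell\bar f\log k.
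\]
\end{lemma}

\begin{proof}
Write $f(z)=\sum_r\hat f(r)e(rz/q)$, so that $\sum_r|\hat f(r)|^2\le\bar f$. The variance equals
\[
\sum_{r\ne0}|\hat f(r)|^2\,\E\Big|\sum_{j=1}^\ell e(jur/q)\Big|^2.
\]
For $r\ne0$, the fraction $ur/q$ is uniform among the reduced fractions modulo $1$ with some denominator $d>1$. It is thus enough to show that
\[
\frac1{\varphi(d)}\sum_{b\in(\Z/d\Z)^\times}\Big|\sum_{j=1}^\ell e(jb/d)\Big|^2\ll\ell\log k.
\]
In the inner sum we may replace $\ell$ by its remainder modulo $d$. Parseval's identity then bounds the left side by $\ell d/\varphi(d)\ll\ell\log d$, which suffices for $d\le k^4$. For $d>k^4$, expand the square. The Ramanujan sum $\sum_be(jb/d)$ has modulus at most $\gcd(j,d)\le|j|$ when $j\ne0$. So the left side is at most $\ell+\ell^3/\varphi(d)\ll\ell$, because $\varphi(d)\gg\sqrt d>k^2$.
\end{proof}

We can now apply Proposition \ref{flow-bound} to an arbitrary ergodic system.

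\begin{theorem}\label{ergodic-theorem}
Let $(X,\nu,T)$ be ergodic and let $F:X\to\mathbb S$ be measurable and $\rho$-separated. For each value $w$ of $F$, put $p_w=\E(\one_{F=w}\mid\cK)$. Suppose that
\[
1-\sum_w\|p_w\|_2^2>\kappa\qquad\text{and}\qquad k\kappa\ge16.
\]
\begin{enumerate}
\item We have $|I_{\PP,k}(F)|\ll\rho^{-1}\big(\log\log k/\log(k\kappa)\big)^{1/2}$.
\item If every $p_w$ is constant, then $\limsup_{r\to\infty}|I_{r!\N,k}(F)|\ll\rho^{-1}\Psi(k\kappa)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{nil-approx}, it suffices to prove both bounds with $F$ replaced by $\E(F\mid Y)$, where $Y=G/\Gamma$ is any nilsystem factor. This function need not be separated, so we introduce an independent coordinate. Let $V=Y\times\T$. By cutting $\T$ into consecutive intervals, define a Borel function $\tilde F$ on $V$, with values among those of $F$, such that $\{\omega:\tilde F(y,\omega)=w\}$ has measure $\E(\one_{F=w}\mid Y)(y)$ for almost every $y$. Give $V^\Z$ the product of $\nu_\cD$ and Haar measure on $\T^\Z$. Then
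\[
\E\,\tilde F(v_1)\cdots\tilde F(v_k)=I_{\cD,k}(\E(F\mid Y)).
\]
By Lemma \ref{nil-lemma}, this measure and the cells $C_{z,u}\times\T^\Z$ form a model for the flow given by any one-parameter subgroup of $G^0\times\T$.

To prove (1), take $\cD=\PP$, and give $V$ its Haar measure. Consider the vector-valued function $\Phi=(\one_{\tilde F=w})_w$ on $V$. The group $G^0\times\T$ is transitive on each component of $V$, so the projection of $\Phi$ to the invariant vectors in $L^2$ is $\Phi_0=(\E(\one_{F=w}\mid c))_w$. This projection lies in the closed convex hull of the orbit of $\Phi$. Since $c$ is $\cK$-measurable,
\begin{equation}\label{convex-hull}
\inf_{g\in G^0\times\T}\Pr\big(\tilde F(gv)=\tilde F(v)\big)=\inf_g\langle g\Phi,\Phi\rangle\le\|\Phi_0\|_2^2\le\sum_w\|p_w\|_2^2<1-\kappa.
\end{equation}
Choose $g$ for which the probability is below $1-\kappa$, and a one-parameter subgroup with $g_1=g$. Then $\eps(1)\ge\kappa$. On the cell with labels $(z,u)$ we have $\eps_j(s)=f_s(z+ju)$, where $f_s(z')$ is the probability that $\tilde F(g_sv)\ne\tilde F(v)$ for $v$ uniform on $c^{-1}(z')\times\T$. The mean of $f_s$ is $\eps(s)$. Lemma \ref{variance-lemma} now gives \eqref{variance-hyp} with $\Lambda\ll\log k$, and Proposition \ref{flow-bound} gives (1).

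To prove (2), take $\cD=r!\N$ with $r\ge q$. Only the cells with $u=0$ have positive measure, and each is shift-invariant. Conditioning on one of them, with label $z$, gives a model with the trivial partition. For this model \eqref{variance-hyp} holds with $\Lambda=1$. Since $p_w$ is constant, $\tilde F=w$ with probability $p_w$ on $c^{-1}(z)\times\T$. Thus \eqref{convex-hull} holds on this component alone, and provides a flow with $\eps(1)\ge\kappa$. Apply Proposition \ref{flow-bound} and average over $z$.
\end{proof}

\section{Anti-concentration and Equidistribution}\label{main-section}

\subsection{Progressions in cyclic groups}

We first bound the characteristic function of $S_{A,k}$.

\begin{prop}\label{char-function}
There is an absolute constant $C_1$ such that, under the hypotheses of Theorem \ref{AP-theorem} and for suitable $N_0(k)$,
\[
|\E\,e(\theta S_{A,k})|\le C_1\Psi(R)/\|\theta\|\qquad(\theta\notin\Z).
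\]
\end{prop}

\begin{proof}
Fix $k$, and suppose that the bound fails for a sequence of triples $(N,A,\theta)$ with $N\to\infty$. Since $16\le R\le k$ and the left side is at most $1$, the numbers $\|\theta\|$ are bounded away from $0$. Pass to a subsequence along which $\alpha$, $\theta\bmod1$ and the law of $(\one_A(x+jd))_{j\in\Z}$ converge. Call the limits $\alpha$, $\theta$ and $\nu$, and again write $R=k\alpha(1-\alpha)$. Then
\begin{equation}\label{failure}
\Big|\int e(\theta(x_1+\dots+x_k))\,d\nu\Big|\ge C_1\Psi(R)/\|\theta\|.
\end{equation}

The measure $\nu$ on $\{0,1\}^\Z$ is shift-invariant, and its coordinates are pairwise independent with mean $\alpha$. Hence, for each $q$, the averages of $x_q,x_{2q},x_{3q},\dots$ tend to $\alpha$ in $L^2$, and almost surely by the ergodic theorem. It follows that $\E(x_0\mid\cK)=\alpha$ on almost every ergodic component of $\nu$. On such a component, Theorem \ref{ergodic-theorem}(2) applies to $F=e(\theta x_0)$, with $\rho=4\|\theta\|$ and $\kappa=\alpha(1-\alpha)$, because $1-\alpha^2-(1-\alpha)^2=2\kappa$.

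Multiplication by a fixed $b\in\N$ permutes $\Z/N\Z$ when $N>b$. So $(x_{bj})_j$ also has law $\nu$, and the integral in \eqref{failure} equals $I_{r!\N,k}(F)$ for every $r$. By dominated convergence, this is the average of the corresponding quantities over the ergodic components. Letting $r\to\infty$ and using Fatou's lemma, we see that the integral is $\ll\Psi(R)/\|\theta\|$. This contradicts \eqref{failure} if $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AP-theorem}]
Put $\eta=C_1\Psi(R)$. By Fourier inversion modulo $m$ and Proposition \ref{char-function},
\begin{align*}
\Big|\Pr(S_{A,k}\equiv s\bmod m)-\frac1m\Big|&\le\frac1m\sum_{b=1}^{m-1}\min\Big(1,\frac\eta{\|b/m\|}\Big)\\
&\le2\int_0^{1/2}\min\Big(1,\frac\eta t\Big)\,dt\ll\Psi(R)\log\log R.
\end{align*}
This is the second assertion, and the first follows on letting $m\to\infty$.
\end{proof}

\subsection{The M\"obius and Liouville functions}

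\begin{proof}[Proof of Theorem \ref{block-theorem}]
By compactness, it suffices to bound $\int e(\theta(x_1+\dots+x_k))\,d\nu$ for each Furstenberg measure $\nu$ of $f$. Every function on $\{-1,0,1\}^k$ is a polynomial in the coordinates. So Theorem \ref{Tao-identity} gives
\[
\int e(\theta(x_1+\dots+x_k))\,d\nu=I_{\PP,k}(F),\qquad F=e(-\theta x_0).
\]
The three numbers $1$ and $e(\pm\theta)$ are at mutual distance at least $\rho=2\|2\theta\|$. As before, it is enough to bound $I_{\PP,k}(F)$ on almost every ergodic component of $\nu$.

By Theorem \ref{MRT} and partial summation, $D^{-1}\sum_{j\le D}x_je(tj)\to0$ in $L^1(\nu)$ for every rational $t$. By the ergodic theorem the convergence also holds almost surely. Thus, on almost every component, $x_0$ is orthogonal to all eigenfunctions whose eigenvalues are roots of unity, that is, $\E(x_0\mid\cK)=0$. The conditional probabilities of $x_0=1,-1,0$ given $\cK$ therefore have the form $\phi,\phi,1-2\phi$, with $0\le\phi\le1/2$.

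The mean of $\phi$ is $1/2$ for $f=\lambda$. For $f=\mu$ it is $3/\pi^2$ on almost every component, by the ergodicity in Theorem \ref{Mirsky}. In both cases,
\[
1-\sum_w\|p_w\|_2^2=\E(4\phi-6\phi^2)\ge\E\phi>\tfrac14.
\]
Theorem \ref{ergodic-theorem}(1) with $\kappa=1/4$ gives the first assertion. The second follows from $e(\lambda(n)/4)=i\lambda(n)$.
\end{proof}

To treat $M(n)$ to even moduli we also need $\theta=1/2$. Here $e(\mu(n)/2)$ depends only on whether $n$ is squarefree, and a direct argument is available.

\begin{lemma}\label{parity}
If $\nu$ is a Furstenberg measure of $\mu$ and $k\ge2$, then $\int(-1)^{x_1+\dots+x_k}\,d\nu\ll(\log k)^{-2}$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. By Theorem \ref{Mirsky}, we must study the parity of the number of elements of $\{1,\dots,k\}$ that remain when a random class modulo $p^2$ is removed for each prime $p$. Let $\mathcal P$ be the set of primes with $2k<p^2\le8k$, so that $|\mathcal P|\asymp\sqrt k/\log k$. Let $\mathcal S$ be the set that remains after using only the primes outside $\mathcal P$.

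The primes with $p^2\le2k$ remove at most $k\sum_pp^{-2}+\sqrt{2k}\le k/2$ elements. Those with $p^2>8k$ remove $\mathrm O(\sqrt k)$ elements on average. Hence $|\mathcal S|\ge k/4$ with probability $1-\mathrm O(k^{-1/2})$.

Condition on such a set $\mathcal S$. Independently for $p\in\mathcal P$, the class modulo $p^2$ meets $\mathcal S$ in one element with probability $|\mathcal S|/p^2\in[1/32,1/2]$, and otherwise misses it. The probability that two classes meet $\mathcal S$ in the same element is at most $|\mathcal P|^2k/(2k)^2\ll(\log k)^{-2}$. The conditional mean of the sign therefore has modulus at most
\[
\prod_{p\in\mathcal P}\Big(1-\frac{2|\mathcal S|}{p^2}\Big)+\mathrm O\big((\log k)^{-2}\big)\le\Big(\frac{15}{16}\Big)^{|\mathcal P|}+\mathrm O\big((\log k)^{-2}\big)\ll(\log k)^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mertens-theorem}]
Let $u_n$ be one of the sequences
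\[
e(\theta M(n))\ \ (\theta\notin\Z),\qquad e\big(\tfrac\theta2(n-L(n))\big)\ \ (\theta\notin\Z),\qquad e(\theta L(n))\ \ (2\theta\notin\Z).
\]
By Theorem \ref{block-theorem} and Lemma \ref{parity}, the numbers $r_k=\limsup_{x\to\infty}|\Elog_{n\le x}u_{n+k}\overline{u_n}|$ tend to $0$ as $k\to\infty$. Logarithmic averages of bounded sequences are asymptotically invariant under shifts. So for each $D\in\N$, the Cauchy--Schwarz inequality gives
\[
\limsup_{x\to\infty}\big|\Elog_{n\le x}u_n\big|^2\le\limsup_{x\to\infty}\Elog_{n\le x}\Big|\frac1D\sum_{j=1}^Du_{n+j}\Big|^2\le\frac1{D^2}\sum_{i,j=1}^Dr_{|i-j|}.
\]
The right side tends to $0$ as $D\to\infty$, so $u_n$ has logarithmic mean zero.

Taking $\theta=b/m$ with $1\le b<m$ shows that $M(n)$ and $\frac12(n-L(n))$ are equidistributed modulo every $m$, and that $L(n)$ is equidistributed modulo every odd $m$. The sets $\{n:|M(n)|\le c\}$ and $\{n:|L(n)|\le c\}$ thus have upper logarithmic density at most $(2c+1)/m$ for every odd $m$. Now let $m\to\infty$.
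\end{proof}

\section{Examples of Concentration}\label{examples}

\subsection{An interval}

Let $A=\{0,1,\dots,(N-1)/2\}$. As $N\to\infty$, the law of $S_{A,k}$ tends to that of
\[
S_k=\sum_{j=1}^k\one_{[0,1/2)}(x+jd),
\]
with $(x,d)$ uniform on $\T^2$. Kesten proved that $(S_k-k/2)/\log k$ converges in law to a centered Cauchy distribution \cite{Kes}. Hence $\Pr(|S_k-k/2|\le\log k)\gg1$ for large $k$, and some value of $S_k$ has probability $\gg1/\log k$. So the exponent $1/2$ in Theorem \ref{AP-theorem} cannot be replaced by any number greater than $1$.

The corresponding sequence of signs has zero entropy. It appears in \cite{FH} and \cite{Saw} as a model of the Liouville function that the dynamical methods of those papers cannot exclude. Our proof of Theorem \ref{Mertens-theorem} does not need to exclude it, since Proposition \ref{flow-bound} applies to this model as well.

\subsection{Progressions that close up}

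Let $k$ be prime and take $N=k$. The points $x+jd$, $1\le j\le k$, are still pairwise independent. However, they fill the group whenever $d\ne0$, so $S_{A,k}=|A|$ with probability at least $1-1/k$ for every set $A$. The same concentration occurs in the arbitrarily large groups $(\Z/k\Z)^n$, for any set defined by a condition on the first coordinate. Thus Theorem \ref{AP-theorem} requires some lower bound on $N$ beyond $N\ge k$, and it is not a consequence of the pairwise independence of the $k$ terms alone.

\end{document}
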